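\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\mcF}{\mathscr{F}}
\newcommand{\mcG}{\mathscr{G}}
\newcommand{\mcK}{\mathscr{K}}
\newcommand{\mcL}{\mathscr{L}}
\newcommand{\mcN}{\mathscr{N}}
\newcommand{\mcT}{\mathscr{T}}
\newcommand{\mcV}{\mathscr{V}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Ee}{\mathbf{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Swan}{Swan}
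\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bilinear forms with trace functions beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a trace function modulo a prime $q$. We prove that bilinear forms with kernel $K(m\bar n)$ are smaller than the large sieve bound by a power of $q$, for all lengths up to $q^{1-\delta}$. This range is optimal, and the result holds for every geometrically irreducible sheaf outside three explicit families of rank one. For the kernel $K(mn)$ and non-hypergeometric sheaves, we obtain a smaller saving in the same range. It follows that Katz's equidistribution theorem for Mellin transforms, for groups without non-trivial characters, remains true with weights given by long Dirichlet polynomials or by central $L$-values of total degree four.

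The proof combines a lower bound for the multiplicity of large singular values with a rigidity theorem for perverse sheaves supported on a hyperplane in a torus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Long bilinear sums of trace functions}

Throughout this paper, $q$ is a prime and $\mcF$ is a middle-extension $\ell$-adic sheaf on $\Gm$ over $\Fq$ which is geometrically irreducible and pure of weight $0$. We write $K$ for its trace function and $c(\mcF)$ for its complexity. For $c=\pm1$ and $M,N<q$, we consider
\[
 B_c(\alpha,\beta)=\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_nK(mn^c),
\]
with arbitrary complex coefficients. Unless $\mcF$ is geometrically a Kummer sheaf, we have
\begin{equation}\label{eq-trivial}
 B_c(\alpha,\beta)\ll\|\alpha\|_2\|\beta\|_2\min\bigl((MN)^{1/2},q^{1/2}\bigr).
\end{equation}
The first bound holds because $K$ is bounded. The second, which we call the \emph{large sieve bound}, follows from the orthogonality of multiplicative characters, because the Mellin transform
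\[
 \widetilde K(\chi)=\frac1{\sqrt q}\sum_{x\in\Fq^\times}K(x)\ov{\chi(x)}
\]
is bounded by Deligne's theorem \cite{WeilII}.

Much is known about the first bound. Kowalski, Michel and Sawin \cite{KMS,Pisa} improved it for hyper-Kloosterman sums. Fouvry, Kowalski, Michel and Sawin \cite{FKMS} then did so for all sheaves with non-solvable monodromy, when $M,N\geq q^\delta$ and $MN\geq q^{3/4+\delta}$.

Our subject is the second bound, which is the relevant one when $MN>q$. The P\'olya--Vinogradov method \cite[Th.\,1.17]{FKM} improves on it only if one of the lengths is below $q^{1/2}$. When $M=N$, the papers just mentioned go only slightly past $q^{1/2}$, and the work of Blomer and Pascadi \cite{BP} on classical Kloosterman sums reaches $q^{7/12}$. For the particular kernel $\Kl_2(mn)$, Shkredov \cite{Shk} obtained a power saving for lengths up to $q^{1-\delta}$. His proof uses growth in $\mathrm{SL}_2(\Fq)$, and no comparable group is attached to a general sheaf. We show that this full range can nevertheless be reached in general. Here is the simplest form of our result.

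\begin{theorem}\label{th-simple}
Assume that $\mcF$ has rank at least $2$. For $0<\delta<1$ and $M,N\leq q^{1-\delta}$, we have
\[
 \sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_nK(m\bar n)\ll\|\alpha\|_2\|\beta\|_2\,q^{1/2-\delta^2/25},
\]
with an implied constant depending only on $\delta$ and $c(\mcF)$.
\end{theorem}

\begin{remark}
(1) Irreducibility is the only condition on the monodromy group. In particular, all the non-solvable sheaves of \cite{FKMS} are included.

(2) The range is optimal: for $M=1$ and $N=q-1$, the norm of the form is already of order $q^{1/2}$. The exponent $\delta^2/25$ is surely not optimal.
\end{remark}

The proof has two main ingredients.
\begin{itemize}
\item The kernel is unchanged when $m$ and $n$ are multiplied by the same prime. Hence one large singular value produces a power of $q$ of them in a slightly bigger matrix. It is then enough to show that a high moment of the singular values of this matrix is \emph{bounded}. Playing multiplicity against a trace is the strategy of Sarnak--Xue \cite{SX} and Bourgain--Gamburd \cite{BG}. For Kloosterman sums, such traces are studied in \cite{Shk,Pascadi,BP}.
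\item The moment is a short average of complete sums in many variables, and we need full square-root cancellation in these sums outside a set of arbitrarily large codimension. As in \cite{FKMS}, we deduce this from a moment estimate, following an idea of Xu \cite{Xu}. Here the moments do not reduce to sums in one variable. We estimate them by classifying the perverse sheaves on a torus which are supported on a hyperplane both before and after convolution with $\mcF$ in each variable (Proposition~\ref{pr-key}).
\end{itemize}

\subsection{General statements}

Let $d(\mcF)=-\chi_c(\mathbf G_{m,\ov{\mathbf F}_q},\mcF)$. This non-negative integer is $0$ exactly for Kummer sheaves, and $1$ exactly for the hypergeometric sheaves of Katz.

\begin{definition}
The pair $(\mcF,c)$ is \emph{admissible} if $d(\mcF)\geq2$, or if $c=-1$ and $\mcF$ has rank at least $2$.
\end{definition}

Thus $(\mcF,-1)$ is admissible unless $\mcF$ is geometrically isomorphic to the sheaf attached to one of the functions
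\begin{equation}\label{eq-exc}
 \chi(x)e(ax/q),\qquad \chi(x)e(a\bar x/q),\qquad \chi(x)\chi'(x-a),
\end{equation}
where $\chi,\chi'$ are multiplicative characters.

\begin{theorem}[Type II estimates]\label{th-main}
Let $(\mcF,c)$ be admissible, let $0<\delta<1$ and let $M,N\leq q^{1-\delta}$. Then
\[
 B_c(\alpha,\beta)\ll\|\alpha\|_2\|\beta\|_2\,q^{1/2}\times
 \begin{cases}
 q^{-\delta^2/25}&\text{if }c=-1,\\[1mm]
 \exp\Bigl(-\dfrac{\delta^2\log q}{110\log\log q}\Bigr)&\text{if }c=1,
 \end{cases}
\]
with an implied constant depending only on $\delta$ and $c(\mcF)$.
\end{theorem}

\begin{remark}
(1) The estimate is false for $K=\chi$. For $K(x)=\chi(x-1)$ and $c=-1$, it would give a power saving for smooth character sums over all intervals of length $q^\delta$, which is a problem of another nature.

(2) The case $c=1$ is less complete than the case $c=-1$. The saving exceeds every power of $\log q$ but is not a power of $q$, and hypergeometric sheaves are not covered. We also do not improve the threshold $q^{3/4}$ of \cite{FKMS} for short sums.
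\end{remark}

The algebraic input is the following result. For $r\geq1$ and $h\in\Fq^{4r}$, put
\begin{equation}\label{eq-W}
 W(h)=\frac1{q^{2r}}\sum_{x\in(\Fq^\times)^{4r}}e\Bigl(\frac{h\cdot x}q\Bigr)\prod_{j=1}^{2r}K(x_{2j-1}x_{2j}^c)\ov{K(x_{2j+1}x_{2j}^c)},
\end{equation}
where $x_{4r+1}=x_1$. Square-root cancellation means that $W(h)\ll1$.

\begin{theorem}\label{th-strat}
Let $(\mcF,c)$ be admissible and let $r\geq1$. There is a subvariety $\mcV\subset\Aa^{4r}_{\Fq}$ of codimension at least $r$ such that $W(h)\ll1$ for $h\notin\mcV(\Fq)$. The degree of $\mcV$ and the implied constant are bounded in terms of $r$ and $c(\mcF)$.
\end{theorem}

\subsection{Moments and weighted equidistribution}

Write $\Ee$ for the average over characters modulo $q$, and let $A(\chi)=\sum_{m\leq M}\alpha_m\chi(m)$. Then
\begin{equation}\label{eq-mellin}
 \Ee\bigl(|A|^2\widetilde K\bigr)=q^{-1/2}B_{-1}(\alpha,\ov\alpha),\qquad
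 \Ee\bigl(A^2\widetilde K\bigr)=q^{-1/2}B_{1}(\alpha,\alpha).
\end{equation}
So Theorem~\ref{th-main} says that $\widetilde K$ is uncorrelated with the square of any Dirichlet polynomial of length $q^{1-\delta}$. This length is just sufficient to treat $L$-functions of degree two. Their \emph{first} moments twisted by Mellin transforms were evaluated in \cite{MAMS}. We obtain the second moments.

\begin{theorem}\label{th-moments}
Let $f$ be a fixed holomorphic Hecke cusp form of level $1$. As $q\to\infty$, uniformly for sheaves of bounded complexity with $d(\mcF)\geq2$, we have
\begin{gather*}
 \sum_{\chi\neq1}|L(1/2,f\otimes\chi)|^2\widetilde K(\chi)=o(q\log q),\qquad
 \sum_{\chi\neq1}|L(1/2,\chi)|^4\widetilde K(\chi)=o(q\log^4q).
\end{gather*}
\end{theorem}

Without the factor $\widetilde K(\chi)$, these sums are asymptotic to positive multiples of $q\log q$ and $q\log^4q$, by \cite{KMS} and \cite{HB} respectively.

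Katz \cite{CE} attaches to $\mcF(1/2)[1]$ a geometric and an arithmetic tannakian group. For all but boundedly many $\chi$, he defines a conjugacy class $\theta_\chi$ in a maximal compact subgroup of the latter, with trace $-\widetilde K(\ov\chi)$.

\begin{corollary}\label{cor-equi}
For each prime $q$, let $\mcF_q$ be a sheaf as above, with complexity bounded independently of $q$. Assume that its two tannakian groups are equal to a fixed group $G\subset\mathrm{GL}_d$ with no non-trivial character. As $q\to\infty$, the classes $\theta_\chi$ become equidistributed for the Haar measure when $\chi$ is counted with any one of the weights
\[
 \Bigl|\sum_{m\leq q^{1-\delta}}\alpha_m\chi(m)\Bigr|^2,\qquad |L(1/2,f\otimes\chi)|^2,\qquad |L(1/2,\chi)|^4.
\]
Here $\delta>0$ is fixed, and $\alpha\neq0$ may depend on $q$ in any way.
\end{corollary}

\subsection{Outline of the paper}

\begin{itemize}
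\item Section~\ref{sec-prelim} collects the results from algebraic geometry that we use.
\item Section~\ref{sec-key} states the rigidity result and reduces it to a lemma about supports. This lemma is proved in Section~\ref{sec-tann} when $d(\mcF)\geq2$, and in Section~\ref{sec-hyp} for hypergeometric sheaves.
\item Sections~\ref{sec-strat} and~\ref{sec-concl} prove Theorems~\ref{th-strat} and~\ref{th-main}. The second of these is elementary and can be read first.
\item Section~\ref{sec-appl} proves the applications, and Section~\ref{sec-ex} gives examples.
\end{itemize}

\subsection*{Notation}

We put $e(z)=e^{2i\pi z}$ and identify $\ov{\mathbf Q}_\ell$ with $\mathbf C$. Complexity is meant in the sense of \cite{qst}. The degree of a variety is the sum of the degrees of its irreducible components. We write $\inv$ for inversion on a torus and $\mathrm D$ for Verdier duality.

\section{Algebro-geometric preliminaries}\label{sec-prelim}

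\subsection{From moments to stratification}

We use the following case of \cite[Th.\,2.4]{FKMS}, which builds on \cite{Xu} and \cite{qst}.

\begin{theorem}\label{th-xu}
Let $\mathscr W$ be a complex on $\Aa^n_{\Fq}$, mixed of integral weights, with trace function $t(\cdot\,;k)$ over each finite extension $k$ of $\Fq$. Assume that $|k|^{-n}\sum_{h\in k^n}|t(h;k)|^{2r}$ is bounded as $k$ varies. Then $t(h;\Fq)\ll1$ outside a subvariety of dimension at most $n-r$. Its degree and the implied constant are bounded in terms of $n$ and the complexity of $\mathscr W$.
\end{theorem}

\subsection{Convolution in one variable}

From here until the end of Section~\ref{sec-depth}, we work over $\ov{\mathbf F}_q$ and omit Tate twists. Supports are closed, and a \emph{constituent} of a perverse sheaf is one of its Jordan--H\"older factors. A \emph{Kummer sheaf} on a torus is a tame lisse sheaf of rank one; on $\Gm$ these are denoted $\mcL_\chi$.

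Let $B$ be a variety and let $\pi\colon\Gm\times B\to B$ be the projection. A simple perverse sheaf on $\Gm\times B$ is \emph{Kummer along $\Gm$} if it has the form $\mcL_\chi[1]\boxtimes S$. For complexes $E$ on $\Gm$ and $P$ on $\Gm\times B$, put
\[
 P*_!E=\mu_!(E\boxtimes P),\qquad P*_*E=\mu_*(E\boxtimes P),\qquad\text{where }\mu(z,x,b)=(zx,b).
\]
The right adjoint of $(\cdot)*_!E$ is $(\cdot)*_*E^\dagger$, where $E^\dagger=\inv^*\mathrm DE$. The next lemma is a relative form of standard facts from \cite{GL,CE}.

\begin{lemma}\label{lm-conv}
Let $P$ be perverse, and let $E$ be perverse and simple.
\begin{enumerate}
\item If $E=\mcL_\chi[1]$, then $P*_!E=\mcL_\chi[1]\boxtimes\pi_!(P\otimes\mcL_\chi^{-1})$, which lies in perverse degrees $0$ and $1$.
\item Otherwise $P*_!E$ and $P*_*E$ are perverse, and all constituents of the kernel and cokernel of $P*_!E\to P*_*E$ are Kummer along $\Gm$.
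\item If $\chi_c(\Gm,E)=1$, then $(\cdot)*_!E$ induces an equivalence on the category of perverse sheaves modulo those whose constituents are Kummer along $\Gm$.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphisms $\pi$ and $\mu$ are affine and smooth, with connected fibers of dimension one. Hence $\pi_!$ and $\mu_!$ have perverse amplitude $[0,1]$, and a simple object with non-zero $\pH^1$ under one of them is a pullback by that morphism \cite[4.1.2, 4.2.4--4.2.6]{BBD}. Together with the projection formula, this gives (1).

For any complex $Q$ on $\Gm\times B$, the map $\pi_!(Q\otimes\mcL_\chi)\to\pi_*(Q\otimes\mcL_\chi)$ is an isomorphism for almost all $\chi$, that is, for all but finitely many. Indeed, only finitely many tame characters occur in the nearby cycles of $Q$ at $0$ and $\infty$ (see \cite[Cor.\,2.3.2]{GL}). Call this complex $\omega_\chi(Q)$. It is perverse if $Q$ is.

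We claim that a simple perverse sheaf $Q$ with $\omega_\chi(Q)=0$ for almost all $\chi$ is Kummer along $\Gm$. Over a dense open subset of $\pi(\supp Q)$, the fibers of $Q$ are shifts of non-zero perverse sheaves of Euler characteristic $0$. Each has a quotient $\mcL_\chi^{-1}[1]$, and this $\chi$ is one of the finitely many exceptions. Some $\chi$ occurs for a dense set of fibers. Then $\pH^1\pi_!(Q\otimes\mcL_\chi)\neq0$, so $Q\otimes\mcL_\chi$ is a pullback, as claimed.

To prove (2), we may assume that $P$ is simple. For almost all $\chi$, the K\"unneth formula shows that $\omega_\chi(P*_!E)=\omega_\chi(P)\otimes\omega_\chi(E)$ is perverse, and that $\omega_\chi$ turns $P*_!E\to P*_*E$ into an isomorphism. If $S=\pH^1(P*_!E)$ were non-zero, we would have $E\boxtimes P=\mu^*S[1]$. By the claim, $S$ would be Kummer along $\Gm$, and so $E$ would be a shifted Kummer sheaf. Thus $P*_!E$ is perverse, and so is $P*_*E$ by duality. The last assertion of (2) also follows from the claim.

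In (3), the kernel of the adjunction map $E*_!E^\dagger\to\delta_1$ has Euler characteristic $0$, so its constituents are shifted Kummer sheaves. By (1), convolution with $E^\dagger$ is a quasi-inverse.
\end{proof}

\subsection{Tannakian categories}

Let $A$ be a subtorus of a torus $T$, with quotient map $\pi_A\colon T\to T/A$. We say that $A$ \emph{stabilizes} a simple perverse sheaf $P$ on $T$ if
\begin{equation}\label{eq-stab}
 P\simeq\mcL\otimes\pi_A^*\ov P[\dim A]
\end{equation}
for a Kummer sheaf $\mcL$ on $T$ and a simple perverse sheaf $\ov P$ on $T/A$. In this case $\supp P$ is stable under $A$. We will use the following theorems of Gabber--Loeser and Katz.

\begin{theorem}\label{th-tann}
\begin{enumerate}
\item The perverse sheaves on $T$, modulo those of Euler characteristic $0$, form a tannakian category under convolution. The dual of $P$ is $P^\dagger$, and its dimension is its Euler characteristic \textup{\cite[Th.\,3.7.5]{GL}}.
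\item A simple perverse sheaf of Euler characteristic $0$ is stabilized by a subtorus of positive dimension \textup{\cite[Th.\,5.1.1]{GL}}.
\item A pure perverse sheaf on $\Gm$ with no Kummer constituent and with finite geometric tannakian group is punctual \textup{\cite[Th.\,8.2]{CE}}.
\item If $d(\mcF)=1$, then $\mcF$ is hypergeometric. At one at least of the points $0$ and $\infty$, it is tame, with a single Jordan block for each character that occurs. The hypergeometric sheaves of rank one all appear in \eqref{eq-exc} \textup{\cite[Th.\,8.4.2, Th.\,8.5.3]{ESDE}}.
\end{enumerate}
\end{theorem}

\section{Sheaves supported on a hyperplane}\label{sec-key}

\subsection{The key proposition}

Fix an admissible pair $(\mcF,c)$ and an integer $r\geq1$. Let $T=\Gm^{2r}$. Its \emph{axes} are the $2r$ coordinate subtori. Put $\eps_i=1$ for $i\leq r$ and $\eps_i=-1$ for $i>r$, and define
\[
 X^{(b)}=\Bigl\{x\in T\ \Big|\ \sum_{i=1}^{2r}\eps_ix_i^{b}=0\Bigr\},\qquad b=\pm1.
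\]
Every coset of an axis meets $X^{(b)}$ in at most one point. In particular, a simple perverse sheaf supported on $X^{(b)}$ is not Kummer along any axis.

A \emph{step} from $X$ to $X'$ consists of two varieties $X,X'\in\{X^{(1)},X^{(-c)}\}$ and of sheaves $\mcF_1,\dots,\mcF_{2r}$, each equal to one of $\mcF$, $\mcF^\vee$, $\inv^*\mcF$, $\inv^*\mcF^\vee$. Here $\mcF^\vee$ is the dual middle-extension sheaf. Given a step, put $F_i=\mcF_i[1]$ and $F=F_1\boxtimes\dots\boxtimes F_{2r}$. By Lemma~\ref{lm-conv}, the functor $(\cdot)*_!F$ is exact on perverse sheaves on $T$.

\begin{definition}
Simple perverse sheaves $P$ and $P'$ on $T$ are \emph{linked} by the step if $\supp P\subset X$, $\supp P'\subset X'$ and $\Hom(P*_!F,P')\neq0$.
\end{definition}

\begin{proposition}\label{pr-key}
For a given step, only finitely many isomorphism classes of sheaves $P'$ occur in linked pairs $(P,P')$.
\end{proposition}

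Being linked is essentially a symmetric relation.

\begin{lemma}\label{lm-sym}
If $P$ and $P'$ are linked, then $P'$ is a constituent of $P*_!F$, and $P$ is a constituent of $P'*_!F^\dagger$. Moreover, $P$ and $P'$ are stabilized by the same subtori.
\end{lemma}

\begin{proof}
The first assertion is clear. By adjunction, $P$ embeds in $P'*_*F^\dagger$. Since $P$ is not Kummer along any axis, Lemma~\ref{lm-conv}\,(2) shows that it is also a constituent of $P'*_!F^\dagger$. If $P$ has the form \eqref{eq-stab}, then
\begin{equation}\label{eq-descent}
 P*_!F=\mcL\otimes\pi_A^*\bigl(\ov P*_!\pi_{A!}(F\otimes\mcL^{-1})\bigr)[\dim A].
\end{equation}
Constituents of a pullback by $\pi_A$ are again pullbacks \cite[4.2.6.2]{BBD}, so $A$ stabilizes $P'$, with the same $\mcL$. The converse is proved in the same way.
\end{proof}

The main point is the following lemma, proved in the next two sections.

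\begin{lemma}\label{lm-pair}
If $P$ and $P'$ are linked, there is a partition of $\{1,\dots,2r\}$ into pairs such that both $P$ and $P'$ are supported on
\[
 Z=\{x\in T\mid\eps_ix_i+\eps_jx_j=0\text{ for each pair }\{i,j\}\}.
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{pr-key}}

Let $Z$ be given by Lemma~\ref{lm-pair}. We identify it with $\Gm^r$ by keeping one coordinate from each pair. For $x,y\in Z$ and a pair $\{i,j\}$, we have $y_i/x_i=y_j/x_j$. By base change, $(P*_!F)|_Z$ is therefore obtained from $P$ by applying the $r$ commuting functors
\[
 Q\longmapsto Q*_!(\mcF_i\otimes\mcF_j)[2],
\]
one along each axis of $\Gm^r$. Apply Lemma~\ref{lm-conv} to the constituents of the perverse sheaf $(\mcF_i\otimes\mcF_j)[1]$. We find that this functor is right $t$-exact. Moreover, for $Q\in\pD^{\leq0}$, each constituent of $\pH^0$ of the image of $Q$ is Kummer along the corresponding axis, for a character $\chi$ such that $\mcL_\chi[1]$ is a constituent of $(\mcF_i\otimes\mcF_j)[1]$.

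Since $P'$ is supported on $Z$, it is a quotient of $\pH^0((P*_!F)|_Z)$. Any one of the $r$ functors can be applied last, so $P'$ is Kummer along every axis of $\Gm^r$. It is thus a shifted external product of $r$ Kummer sheaves, each taken from a finite list. \qed

\section{Proof of Lemma~\ref{lm-pair} when $d(\mcF)\geq2$}\label{sec-tann}

Let $A$ be maximal among the subtori which stabilize $P$. By Lemma~\ref{lm-sym}, it is also maximal for $P'$. Write both sheaves in the form \eqref{eq-stab}, with the same $\mcL$. By maximality and Theorem~\ref{th-tann}\,(2), the sheaves $\ov P$ and $\ov P{}'$ have non-zero Euler characteristic.

Partition the indices into \emph{blocks}, with $i$ and $j$ in the same block if the characters $x_i$ and $x_j$ agree on $A$. The supports of $P$ and $P'$ are stable under $A$. By linear independence of characters, the equation of $X$ (resp.\ $X'$) therefore holds block by block on $\supp P$ (resp.\ $\supp P'$). In particular, no block is a singleton, and it is enough to show that each block has exactly two elements.

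Suppose on the contrary that the block of some index, say $1$, has at least three elements. Since no block is a singleton, the $i$-th axis maps isomorphically onto a subtorus $C_i$ of $T/A$. We have
\begin{equation}\label{eq-inter}
 C_1\cap C_i=\{1\}\qquad\text{for }i\neq1.
\end{equation}
Indeed, if an element of $A$ has all its coordinates outside $\{1,i\}$ equal to $1$, then its first coordinate is also $1$, because the block of $1$ is not contained in $\{1,i\}$.

Let $\ov F_i$ be the twist of $F_i$ by the restriction of $\mcL^{-1}$ to the $i$-th axis, viewed as a perverse sheaf on $C_i$. The objects $\ov P$, $\ov P{}'$, $\ov F_1,\dots,\ov F_{2r}$ are simple in the tannakian category of $T/A$. The subcategory they generate is therefore the category of representations of a reductive group $G$. By \eqref{eq-descent},
\begin{equation}\label{eq-incl}
 \ov P{}'\subset\ov P\otimes\ov F_1\otimes\dots\otimes\ov F_{2r}
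\end{equation}
as representations of $G$. The direct sums of simple objects supported on $C_1$ form a tannakian subcategory. It consists of the representations which are trivial on a certain normal subgroup $H$ of $G$.

\begin{lemma}\label{lm-irr}
The representations $\ov P$, $\ov P{}'$, and $\ov F_i$ for $i\neq1$, are irreducible under $H$.
\end{lemma}

\begin{proof}
Let $V$ be one of them, and suppose that it is reducible under $H$. The trivial representation of $G$ occurs only once in $\End(V)$. Hence $\End(V)^H$ contains a simple object $S\neq\delta_1$, and $S$ is supported on $C_1$.

If $V=\ov F_i$, then $S$ is also supported on $C_i$, which contradicts \eqref{eq-inter}.

Let $V=\ov P$; the case of $\ov P{}'$ is identical. There is a non-zero map $S\otimes\ov P\to\ov P$, so $\ov P$ is a constituent of $S*_!\ov P$. Since $\supp P$ is stable under $A$ and meets each coset of the first axis at most once, the projection from $\supp\ov P$ to $B=(T/A)/C_1$ is injective. Choose an open subset of $B$ over which $\supp\ov P$ is finite and non-empty. Over this open set, $S*_!\ov P$ is the direct image of the simple perverse sheaf $S\boxtimes\ov P$ by a finite injective morphism. It is therefore simple, with support $(\supp S)\cdot(\supp\ov P)$. It can equal $\ov P$ only if $\supp S=\{1\}$, which is a contradiction.
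\end{proof}

Let $\mathfrak a$ be a $G$-stable complement to $\Lie(H)$ in $\Lie(G)$. The group $H$ acts trivially on $\mathfrak a\simeq\Lie(G/H)$, so the actions of $\mathfrak a$ and $H$ commute in every representation. By Lemma~\ref{lm-irr} and Schur's lemma, $\mathfrak a$ acts by scalars on $\ov P$, on $\ov P{}'$, and on $\ov F_i$ for $i\neq1$. By \eqref{eq-incl}, the dual of $\ov F_1$ embeds in
\[
 (\ov P{}')^\dagger\otimes\ov P\otimes\ov F_2\otimes\dots\otimes\ov F_{2r},
\]
so $\mathfrak a$ acts by scalars on $\ov F_1$ as well. As $H$ acts trivially on $\ov F_1$, we conclude that $G$ acts on $\End(\ov F_1)$ through a finite group.

Twisting by a Kummer sheaf is a tensor equivalence, so $\End(F_1)$ has finite tannakian group. By Theorem~\ref{th-tann}\,(3), it is a sum of punctual objects $\delta_t$. Its tannakian group is then dual to the subgroup of $\ov{\mathbf F}_q^\times$ generated by these $t$, and hence is cyclic. But an irreducible representation with cyclic projective image has dimension one, whereas $F_1$ has dimension $d(\mcF)\geq2$. This contradiction proves Lemma~\ref{lm-pair} in this case. \qed

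\section{Proof of Lemma~\ref{lm-pair} for hypergeometric sheaves}\label{sec-hyp}

We now assume that $d(\mcF)=1$. Then $c=-1$, so that $X=X'=X^{(1)}$, and $\mcF$ has rank at least $2$. Let $A_{ij}$ be the subtorus on which $x_i=x_j$ and all other coordinates are $1$. We will prove:
\begin{equation}\label{eq-goal}
 \text{for each $i$, there is $j\neq i$ such that $A_{ij}$ stabilizes $P$ and $P'$.}
\end{equation}
This is sufficient. Indeed, a subset of $X$ which is stable under $A_{ij}$ satisfies $\eps_ix_i+\eps_jx_j=0$. If non-empty, it cannot also be stable under $A_{ik}$ for $k\neq j$. So the pairs $\{i,j\}$ form a partition.

We take $i=1$, the other indices being treated in the same way. By Theorem~\ref{th-tann}\,(4), the local monodromy of $\mcF_1$ is tame and \emph{non-scalar} at $0$ or at $\infty$. We will only use the conclusions of Lemma~\ref{lm-sym}, which are unchanged if $(P,P',F)$ is replaced by $(P',P,F^\dagger)$. So we may assume that this point is $\infty$. Let $\mcT$ be the tame lisse sheaf on $\Gm$ with the same local monodromy at $\infty$ as $\mcF_1$.

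Write $T=\Gm\times T'$, with first coordinate $y$, and put $\sigma=-\sum_{i\geq2}\eps_ix_i$. The variety $X$ is given by $y=\sigma$. We identify it with the open set $T^\circ=\{\sigma\neq0\}$ of $T'$, and view $P$ as a sheaf on $T^\circ$. We write $u$ for the inclusion $T^\circ\to T'$, and also for its product with $\Gm$.

\subsection{Nearby cycles at infinity}

\begin{lemma}\label{lm-nearby}
Every constituent of $Q=u_{!*}(P\otimes\mcT(1/\sigma))$ is Kummer along an axis of $T'$.
\end{lemma}

\begin{proof}
On the product of any variety with $T'$, let $\mcN$ be the category of perverse sheaves each of whose constituents is Kummer along some axis of $T'$. Let $\Phi_!$ and $\Phi_*$ be the two convolutions with $F_2\boxtimes\dots\boxtimes F_{2r}$ along $T'$. By Lemma~\ref{lm-conv}, they are exact, they preserve $\mcN$, and they induce the same equivalence modulo $\mcN$.

The multiplication map $\Gm\times X\to T$, with $\Gm$ acting on the first coordinate, is an open immersion. The two convolutions of $P$ with $F_1$ along the first axis are thus the extensions by $u_!$ and $u_*$ of the simple perverse sheaf $P\otimes\mcF_1(y/\sigma)[1]$. By Lemma~\ref{lm-conv}\,(2), all their constituents other than
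\[
 R=u_{!*}\bigl(P\otimes\mcF_1(y/\sigma)[1]\bigr)
\]
are Kummer along the first axis. This property is preserved by $\Phi_!$, and $P'$ does not have it. Hence $P'$ is a constituent of $\Phi_!R$. Since $R$ is simple and $P'\notin\mcN$, it follows that $\Phi_!R\simeq P'$ modulo $\mcN$.

Let $v$ be the inclusion of $\Gm\times T'$ in $(\Gm\cup\{\infty\})\times T'$. The functors $v_!$ and $v_*$ are exact and preserve $\mcN$. Call a perverse sheaf $S$ \emph{clean} if $v_!S\to v_*S$ is an isomorphism modulo $\mcN$. This depends only on $S$ modulo $\mcN$. Since $v_!$ commutes with $\Phi_!$ and $v_*$ commutes with $\Phi_*$, the sheaf $S$ is clean if and only if $\Phi_!S$ is clean.

The variety $X$ is closed in $(\Gm\cup\{\infty\})\times T'$, so $P'\otimes\mcL_\chi(y)$ is clean for every $\chi$. Hence $R\otimes\mcL_\chi(y)$ is clean too. The cone of $v_!\to v_*$ is, up to shift, the cone of the nilpotent monodromy operator on unipotent nearby cycles. A nilpotent endomorphism of a non-zero object is not invertible. We deduce that the tame nearby cycles of $R$ along $y=\infty$ lie in $\mcN$.

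It remains to compute them. The function $\sigma/y$ is regular along the divisor $y=\infty$ and vanishes there. Hence $R$ agrees with
\[
 R_0=u_{!*}\bigl(P\otimes\mcT(y/\sigma)[1]\bigr)
\]
on the punctured henselization along this divisor, and the two have the same nearby cycles. As $\mcT$ is an iterated extension of Kummer sheaves, $P\otimes\mcT(y/\sigma)[1]$ and $R_0$ are iterated extensions of objects of the form $\mcL_\chi(y)[1]\boxtimes S$. On such extensions, the nearby cycle functor and the shifted restriction to $y=1$ are both exact, and both send $\mcL_\chi(y)[1]\boxtimes S$ to $S$. The restriction also commutes with $u_!$ and $u_*$, hence with $u_{!*}$. So the nearby cycles of $R_0$ have the same constituents as $R_0|_{y=1}[-1]=Q$.
\end{proof}

\subsection{Conclusion}

For each character $\rho$ such that $\mcL_\rho$ occurs in $\inv^*\mcT$, the sheaf
\[
 P_\rho=u_{!*}(P\otimes\mcL_\rho(\sigma))
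\]
is a constituent of $Q$. Fix one such $\rho$. By Lemma~\ref{lm-nearby}, there is $j\geq2$ with $P_\rho=\mcL_\chi(x_j)[1]\boxtimes S$, where $S$ is a simple perverse sheaf in the remaining variables $x''$. Write $\sigma=-\eps_jx_j+\tau(x'')$.

If $\tau$ vanishes on $\supp S$, then $x_1=-\eps_jx_j$ on $\supp P$, and the formula for $P_\rho$ shows that $A_{1j}$ stabilizes $P$. By Lemma~\ref{lm-sym}, this proves \eqref{eq-goal}.

Suppose that $\tau$ does not vanish identically on $\supp S$. In the coordinates $(\sigma,x'')$, the set $\{\tau\neq0\}\subset T'$ is an open neighborhood of $\{0\}\times\{\tau\neq0\}$. On this set we have
\[
 Q=\mcL_\chi(x_j)\otimes(\mathscr E(\sigma)[1]\boxtimes S),
\]
where $\mathscr E$ is the middle extension to $\Aa^1$ of $\mcL_\rho^{-1}\otimes\inv^*\mcT$. Since the monodromy of $\mcT$ is not scalar, one of two cases occurs.

\emph{The monodromy of $\mathscr E$ at $0$ has a non-trivial unipotent Jordan block.} Then $\delta_0$ is a constituent of $\mathscr E[1]$, so $Q$ has a constituent supported on $\{\sigma=0\}$. This contradicts Lemma~\ref{lm-nearby}, because each coset of an axis of $T'$ meets $\{\sigma=0\}$ at most once.

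\emph{A second character $\rho'\neq\rho$ occurs in $\inv^*\mcT$.} The support of $P_{\rho'}$ is the irreducible variety $\Omega=\Gm\times\supp S$. Since $\rho'/\rho$ is non-trivial, the stalks of $P_{\rho'}$ vanish on $D=\Omega\cap\{\sigma=0,\ \tau\neq0\}$, which has codimension one in $\Omega$. By Lemma~\ref{lm-nearby}, $P_{\rho'}$ is Kummer along some axis, so its stalks vanish on the orbit of $D$ under that axis. This orbit lies in $\Omega$ and has dimension $\dim D+1$, so it is dense in $\Omega$. This is again a contradiction.

This completes the proof of Lemma~\ref{lm-pair}, and hence of Proposition~\ref{pr-key}. \qed

\section{Moment estimates and stratification}\label{sec-strat}

\subsection{Chains of steps}\label{sec-depth}

Consider a chain of steps from $X_0$ to $X_1$, from $X_1$ to $X_2$, and so on. All the $X_j$ have dimension $n=2r-1$. The $j$-th step defines a sheaf $\mcG_j=\bigotimes_i\mcF_i(y_i/x_i)$ on $X_{j-1}\times X_j$, and a functor
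\[
 \Psi_j(P)=(P*_!F)|_{X_j}
\]
from complexes on $X_{j-1}$ to complexes on $X_j$, with kernel $\mcG_j[2r]$. By Lemma~\ref{lm-conv}, this functor is right $t$-exact, and it stays so on the product with any other variety. The same holds for the transposed functor $\Psi_j^t$, defined by the same kernel.

Define complexes $\mcK_j$ on $X_j\times X_0$ by
\[
 \mcK_0=\Delta_*\ov{\mathbf Q}_\ell[n],\qquad \mcK_j=(\Psi_j\times\mathrm{Id})(\mcK_{j-1}),
\]
where $\Delta$ is the diagonal. Thus $\mcK_j$ is the direct image with compact supports of
\begin{equation}\label{eq-chain}
 (\mcG_1\otimes\dots\otimes\mcG_j)[n+2rj]
\end{equation}
under the projection from $X_0\times\dots\times X_j$.

\begin{proposition}\label{pr-depth}
We have $\mcK_j\in\pD^{\leq-n}$ for all $j\geq n$.
\end{proposition}

\begin{proof}
Let $-t_j$ be the largest perverse degree in which $\mcK_j$ has non-zero cohomology, with $t_j=+\infty$ if $\mcK_j=0$. Then $t_0=0$ and $t_j\geq t_{j-1}$. It is enough to show that if $t_j=t_{j-1}=t<\infty$, then $t\geq n$.

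For some $i$, the support of $\mathscr H^i(\mcK_j)$ has an irreducible component of dimension $-t-i$. Let $S$ be a small enough dense open subset of the closure of its image in $X_0$, and put $s=t+\dim S$. Counting dimensions of fibers, we see that for every closed point $b\in S$ the restrictions of $\mcK_{j-1}$ and $\mcK_j$ over $b$ satisfy
\[
 \mcK_{j-1,b}\in\pD^{\leq-s},\qquad \mcK_{j,b}\in\pD^{\leq-s},\qquad \pH^{-s}(\mcK_{j,b})\neq0.
\]
Since $\mcK_{j,b}=\Psi_j(\mcK_{j-1,b})$, right exactness gives
\[
 \pH^{-s}(\mcK_{j,b})=\pH^0\Psi_j\bigl(\pH^{-s}(\mcK_{j-1,b})\bigr).
\]
Let $P'$ be a simple quotient of this sheaf. There is a non-zero map from $\pH^{-s}(\mcK_{j-1,b})*_!F$ to $P'$. As convolution with $F$ is exact, some constituent of $\pH^{-s}(\mcK_{j-1,b})$ is linked to $P'$. By Proposition~\ref{pr-key}, one and the same $P'$ occurs for a dense set of points $b\in S$.

For these $b$, we have $\Hom(\mcK_{j,b},P'[s])\neq0$. By duality, $H_c^{-s}(X_j,\mcK_{j,b}\otimes\mathrm DP')\neq0$. Let $p$ be the projection to $X_0$, and put $C=p_!(\mcK_j\otimes\mathrm DP')$. We have shown that the support of $\mathscr H^{-s}(C)$ has dimension at least $\dim S=s-t$. On the other hand, by \eqref{eq-chain},
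\[
 C=(\Psi_1^t\circ\dots\circ\Psi_j^t)(\mathrm DP')[n]\in\pD^{\leq-n}.
\]
So this support has dimension at most $s-n$, and $t\geq n$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-strat}}

For a finite extension $k$ of $\Fq$, define $W(h;k)$ by the analogue of \eqref{eq-W} over $k$. By the trace formula and \cite{WeilII}, these are the trace functions of a complex on $\Aa^{4r}$, mixed of integral weights. This complex is built from $\mcF$ and an Artin--Schreier sheaf by duals, pullbacks, tensor products and one direct image. By \cite[Th.\,6.8]{qst}, its complexity is bounded in terms of $r$ and $c(\mcF)$. By Theorem~\ref{th-xu}, it is enough to prove
\begin{equation}\label{eq-moment}
 \sum_{h\in k^{4r}}|W(h;k)|^{2r}\ll|k|^{4r}.
\end{equation}

In \eqref{eq-W}, replace each $x_{2j}$ by $x_{2j}^{-c}$, so that all the arguments of $K$ become quotients. Then expand $|W|^{2r}$ as a product of $r$ copies of $W$ and $r$ copies of $\ov W$. Each variable $x_j$ becomes a point of $T(k)$. The sum over $h_j$ gives a factor $|k|$, and forces this point to lie on $X^{(1)}$ if $j$ is odd and on $X^{(-c)}$ if $j$ is even. The trace function of $\mcF^\vee$ is $\ov K$, because $\mcF$ is a pure middle extension. Hence
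\begin{equation}\label{eq-open}
 \sum_{h\in k^{4r}}|W(h;k)|^{2r}=|k|^{4r-4r^2}\sum_{y\in Y(k)}t_{\mcG}(y;k),
\end{equation}
where $Y$ is the product of these $4r$ varieties, and $\mcG$ is the tensor product of the sheaves attached to a closed cycle of $4r$ steps. The sheaf $\mcG$ is mixed of weights $\leq0$.

Cut the cycle at two opposite vertices. We obtain two chains of $2r$ steps with the same endpoints. Since $2r\geq n$, their kernels $\mcK$ and $\mcK'$ lie in $\pD^{\leq-n}$ by Proposition~\ref{pr-depth}. The tensor product of two objects of $\pD^{\leq0}$ has no compactly supported cohomology in positive degrees, by Verdier duality. By \eqref{eq-chain}, it follows that the complex
\[
 R\Gamma_c(Y_{\ov{\mathbf F}_q},\mcG)[2n+8r^2]=R\Gamma_c(\mcK\otimes\mcK')
\]
is concentrated in degrees $\leq-2n$. In other words, $H^i_c(Y_{\ov{\mathbf F}_q},\mcG)=0$ for $i>8r^2$. By Deligne's theorem, the sum over $Y(k)$ in \eqref{eq-open} is $O(|k|^{4r^2})$, with a constant independent of $k$. This gives \eqref{eq-moment}. \qed

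\section{Multiplicity and conclusion of the proof}\label{sec-concl}

We now prove Theorem~\ref{th-main}, which contains Theorem~\ref{th-simple}. Implied constants may depend on $\delta$ and $c(\mcF)$, and we may assume that $q$ is large. Put
\[
 r=\lceil2/\delta\rceil\leq3/\delta,\qquad L=q^{\delta/2}.
\]
Let $U$ be the matrix $(q^{-1/2}K(mn^c))_{1\leq m,n<q}$. Its operator norm is $\max_\chi|\widetilde K(\chi)|\ll1$. Let $U_0$ be its submatrix with $m,n\leq q/L$. We write $\|\cdot\|_{(4r)}$ for the Schatten norm, that is, the $\ell^{4r}$-norm of the singular values.

\subsection{Reduction to complete sums}

\begin{proposition}\label{pr-schatten}
We have $\|U_0\|_{(4r)}\ll1$.
\end{proposition}

\begin{proof}
Let $J=\lfloor L/4\rfloor$ and
\[
 w(x)=\Bigl|\frac1J\sum_{h=1}^Je\Bigl(\frac{hx}q\Bigr)\Bigr|^2=\sum_{|h|<J}\kappa(h)e\Bigl(\frac{hx}q\Bigr).
\]
We have $0\leq\kappa(h)\leq1/J$ and $\sum_h\kappa(h)=1$. Also $w(x)\geq1/2$ for $1\leq x\leq q/L$. Viewing $w$ as a diagonal matrix, we get $\|U_0\|_{(4r)}\leq2\|w^{1/2}Uw^{1/2}\|_{(4r)}$, and
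\[
 \|w^{1/2}Uw^{1/2}\|_{(4r)}^{4r}=\Tr\bigl((wUwU^*)^{2r}\bigr)=\sum_{|h_1|,\dots,|h_{4r}|<J}\kappa(h_1)\cdots\kappa(h_{4r})W(h).
\]
By Theorem~\ref{th-strat}, the terms with $h\notin\mcV(\Fq)$ contribute $O(1)$. Since $\mcV$ has bounded degree and dimension at most $3r$, it contains $O(J^{3r})$ of the points $h$ (see \cite[Lemma\,1.7]{Xu}). For these, we use the bound $W(h)\ll q$, which holds because $W(h)$ is the trace of a matrix of size $q-1$ and bounded norm. The total is $\ll1+qJ^{-r}\ll1$.
\end{proof}

Let $\lambda$ be the norm of the submatrix of $U$ with $m\leq M$ and $n\leq N$. It remains to bound $\lambda$. Choose unit vectors $\alpha$ and $\beta$ with $q^{-1/2}B_c(\alpha,\beta)=\lambda$. For a positive integer $a\leq L$, let $\alpha^{(a)}$ be the vector whose entry at $am$ is $\alpha_m$, and whose other entries are $0$. Define $\beta^{(a)}$ in the same way. These vectors are supported in $[1,q/L]$.

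We will use two standard facts. The Schatten norm of a square matrix is at least the $\ell^{4r}$-norm of its diagonal. Multiplying by a matrix $S$ increases the Schatten norm by a factor at most the operator norm $\|S\|$.

\subsection{The case $c=-1$}

Let $S_\alpha$ and $S_\beta$ be the matrices with columns $\alpha^{(p)}$ and $\beta^{(p)}$, where $p$ runs over the primes in $(L/2,L]$. An integer below $q$ is divisible by $O(1)$ of these primes. Each row of $S_\alpha$ and $S_\beta$ thus has $O(1)$ non-zero entries, and the Cauchy--Schwarz inequality gives $\|S_\alpha\|,\|S_\beta\|\ll1$.

Since $K(pm\,\ov{pn})=K(m\bar n)$, every diagonal entry of $S_\alpha^tU_0S_\beta$ is equal to $\lambda$. Proposition~\ref{pr-schatten} gives
\[
 \frac L{\log L}\lambda^{4r}\ll\|S_\alpha^tU_0S_\beta\|_{(4r)}^{4r}\ll1.
\]
As $\delta/(8r)\geq\delta^2/24$, we obtain $\lambda\ll q^{-\delta^2/25}$.

\subsection{The case $c=1$}

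Let $\nu=\lfloor\delta\log q/(6\log\log q)\rfloor$. An integer below $q$ has $O(\log q)$ prime factors, so
\[
 \sum_{p\leq(\log q)^3}\Bigl(\sum_{p\mid m}|\alpha_m|^2+\sum_{p\mid n}|\beta_n|^2\Bigr)\ll\log q.
\]
Let $D$ be the product of the $\nu$ primes for which the term in parentheses is smallest. Then $D\leq L$, and these $\nu$ terms add up to $O(1/\log q)$. Replace by $0$ all entries of $\alpha$ and $\beta$ whose index is not coprime to $D$. This changes each vector by $o(1)$ in norm. By the definition of $\lambda$, the new vectors satisfy $q^{-1/2}|B_1(\alpha,\beta)|\geq\lambda/2$.

Let $S_\alpha$ and $S_\beta$ now have columns $\alpha^{(a)}$ and $\beta^{(D/a)}$, where $a$ runs over the $2^\nu$ divisors of $D$. In each matrix, the columns have disjoint supports, so $\|S_\alpha\|,\|S_\beta\|\leq1$. Let $U_0'$ be the analogue of $U_0$ for the function $x\mapsto K(\ov Dx)$. This is the trace function of a multiplicative translate of $\mcF$, to which Proposition~\ref{pr-schatten} applies. Every diagonal entry of $S_\alpha^tU_0'S_\beta$ equals $q^{-1/2}B_1(\alpha,\beta)$. Hence $2^\nu\lambda^{4r}\ll1$, and
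\[
 \lambda\ll\exp\Bigl(-\frac{\log2}{72}\cdot\frac{\delta^2\log q}{\log\log q}\Bigr).
\]
Since $(\log2)/72>1/110$, Theorem~\ref{th-main} follows. \qed

\section{Moments of $L$-functions and weighted equidistribution}\label{sec-appl}

\subsection{Proof of Theorem~\ref{th-moments}}

Let $\Lambda(\chi)$ denote $L(1/2,f\otimes\chi)$ or $L(1/2,\chi)^2$. Accordingly, let $a(n)$ be the normalized Hecke eigenvalue of $f$ or the divisor function, and let $t=1$ or $t=4$. In both cases $a(n)$ is real and
\begin{equation}\label{eq-RS}
 \sum_{n\leq x}a(n)^2\ll x(\log2x)^{t-1}.
\end{equation}
We treat even and odd characters separately. The parity is detected by the factor $(1\pm\chi(-1))/2$, and $\chi(-1)\widetilde K(\chi)$ is the Mellin transform of $K(-x)$, so this causes no difficulty.

Let $\eps(\chi)$ be the normalized Gauss sum. For $\chi\neq1$ of given parity, the approximate functional equation \cite[Th.\,5.3, Prop.\,5.4]{IK} reads
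\[
 \Lambda(\chi)=S(\chi)+\xi\,\eps(\chi)^2\,\ov{S(\chi)},\qquad S(\chi)=\sum_{n\geq1}\frac{a(n)\chi(n)}{\sqrt n}V\Bigl(\frac nq\Bigr).
\]
Here $\xi=\pm1$ is fixed, and $V$ is a fixed real function which decays rapidly at infinity and satisfies $V(y)=1+O(y^\gamma)$ for some $\gamma>0$.

Fix a small $\delta>0$ and put $A(\chi)=\sum_{n\leq q^{1-\delta}}a(n)\chi(n)n^{-1/2}$. We apply orthogonality on each interval $(jq,(j+1)q]$, and then the triangle inequality and \eqref{eq-RS}. For $q$ large in terms of $\delta$, this gives
\begin{equation}\label{eq-approx}
 \Ee|A|^2\ll(\log q)^t,\qquad \Ee|S-A|^2\ll\delta(\log q)^t,
\end{equation}
with constants independent of $\delta$. Moreover $|A(\chi)|^2\ll q^{1-\delta}(\log q)^t$ for every $\chi$, so any bounded set of characters may be ignored in averages of $|A|^2$. Up to an error $O(\delta^{1/2}(\log q)^t)$, we are reduced to bounding
\[
 \Ee\bigl(|A|^2\widetilde K\bigr),\qquad \Ee\bigl(A^2\,\ov\eps^{\,2}\widetilde K\bigr),\qquad \Ee\bigl(\ov A^{\,2}\eps^2\widetilde K\bigr).
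\]

The first average tends to $0$ by \eqref{eq-mellin} and Theorem~\ref{th-main}. The third is the complex conjugate of the second for the sheaf $\inv^*\mcF^\vee$.

For the second, note that $\ov{\eps(\chi)}^{\,2}$ is the Mellin transform of $\Kl_2$. The Kloosterman sheaf is an invertible object of the tannakian category. Its middle convolution with $\mcF$, normalized to have weight $0$, is therefore a geometrically irreducible sheaf $\mcF'$ with $d(\mcF')=d(\mcF)\geq2$. By \cite[Th.\,6.8, Th.\,6.15]{qst}, the sheaf $\mcF'$ has bounded complexity and differs from the convolution with compact supports by boundedly many Kummer constituents. Hence $\ov\eps^{\,2}\widetilde K$ agrees, up to sign and outside a bounded set of characters, with the Mellin transform attached to $\mcF'$. By \eqref{eq-mellin} and the case $c=1$ of Theorem~\ref{th-main}, the second average also tends to $0$.

Letting $q\to\infty$ and then $\delta\to0$ proves the theorem. \qed

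\subsection{Proof of Corollary~\ref{cor-equi}}

For each of the three weights, a bounded set of characters carries a proportion $o(1)$ of the total mass. For the first weight, this follows from the Cauchy--Schwarz inequality, since the total mass is $(q-1)\|\alpha\|_2^2$. For the other two, it follows from \eqref{eq-approx} and the asymptotic formulas of \cite{KMS,HB}.

Let $\varrho$ be a non-trivial irreducible representation of $G$. By assumption, $\dim\varrho\geq2$. Since the two tannakian groups are equal, $\varrho$ corresponds to a geometrically irreducible sheaf $\mcF_\varrho$, which we normalize to have weight $0$, with $d(\mcF_\varrho)=\dim\varrho$. Outside a bounded set of characters, $\Tr\varrho(\theta_\chi)=-\widetilde K_\varrho(\ov\chi)$, where $K_\varrho$ is the trace function of $\mcF_\varrho$ (see \cite{CE}). This sheaf is a constituent of a convolution of a fixed number of copies of $\mcF_q[1]$ and its tannakian dual, so its complexity is bounded \cite{qst}. By \eqref{eq-mellin} and Theorems~\ref{th-main} and~\ref{th-moments}, the weighted mean of $\Tr\varrho(\theta_\chi)$ tends to $0$. We conclude by the Weyl criterion. \qed

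\section{Examples of admissible sheaves}\label{sec-ex}

\subsection{Sheaves of rank at least two}

These are all admissible for $c=-1$. They include the hyper-Kloosterman sums $\Kl_k$ for $k\geq2$, with or without characters, the symmetric powers of $\Kl_2$, and the normalized Frobenius traces of any family of elliptic curves with non-constant $j$-invariant. The bounds hold uniformly for the functions $K(ax)$ with $a\in\Fq^\times$.

\subsection{Non-hypergeometric sheaves}

The Euler--Poincar\'e formula gives
\[
 d(\mcF)=\Swan_0(\mcF)+\Swan_\infty(\mcF)+\sum_{x\in\ov{\mathbf F}_q^\times}\bigl(\mathrm{drop}_x(\mcF)+\Swan_x(\mcF)\bigr),
\]
so the condition $d(\mcF)\geq2$ can be read from local data. For large $q$, it holds for the following functions, to which both parts of Theorem~\ref{th-main} apply:
\begin{itemize}
\item $e(g(x)/q)$, for a fixed rational function $g\in\mathbf Q(x)$ not of the form $ax^{\pm1}+b$;
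\item $\chi(g(x))$, for $\chi\neq1$ and a polynomial $g$ with at least two simple non-zero roots;
\item $\Kl_k(x+a)$, for $k\geq2$ and $a\neq0$;
\item the $j$-th symmetric power of $\Kl_2$, for $j\geq3$.
\end{itemize}

\subsection{Evans sums}

For $K(x)=e((x-\bar x)/q)$, both tannakian groups are $\mathrm{SL}_2$ by \cite[Ch.\,14]{CE}. Corollary~\ref{cor-equi} therefore shows that the real numbers
\[
 \frac1{\sqrt q}\sum_{x\in\Fq^\times}\chi(x)e\Bigl(\frac{x-\bar x}q\Bigr)
\]
follow the Sato--Tate law when $\chi$ is weighted by $|L(1/2,\chi)|^4$, by $|L(1/2,f\otimes\chi)|^2$, or by the squared modulus of any non-zero Dirichlet polynomial of length $q^{1-\delta}$.

\end{document}
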